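\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}

\title{Tight Space Bounds for Incremental Filters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An incremental filter solves the problem for which Bloom filters were invented: it receives up to $n$ keys one at a time, and answers membership queries with no false negatives and with false-positive rate $\eps$. If the keys are known in advance, about $n\log\eps^{-1}$ bits suffice. Lovett and Porat showed that receiving them online costs extra space, but the size of this cost has remained open. We prove that, for $2^{-n^{1/3}}\le\eps\le 1/2$ and a large enough universe, the optimal space is
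\[
n\log\eps^{-1}+\Theta\big(n/\log\eps^{-1}\big)
\]
bits. For $\eps=o(1)$, the hidden constant lies between $3.42$ and $6.79$. Our second result concerns constant error rates. At $\eps=1/2$, we place the optimum between $1.35n$ and $1.425n$ bits, so the Bloom filter is not optimal there, but is within $7\%$ of optimal. The lower bounds rest on a dichotomy resembling one that Hu, Kuszmaul, Liang, and Zhou used for value-dynamic retrieval. The upper bounds repeatedly shrink a table of fingerprints, using maps that are chosen to create collisions.
\end{abstract}

\section{Introduction}

Many systems need to remember, approximately, which items they have already seen. A crawler tracks the pages it has visited, and a cache tracks the objects that have been requested before. The items arrive one at a time, are never removed, and are too numerous to store. Bloom \cite{Blo70} gave the first solution in 1970. This paper is about how much memory the task requires.

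Formally, an \emph{incremental filter} with capacity $n$ and error rate $\eps$ maintains an initially empty set $S\subseteq[U]$ of at most $n$ keys under two operations:
\begin{itemize}
\item \textsc{Insert}: Given $x\notin S$, add $x$ to $S$.
\item \textsc{Query}: Given $x$, accept if $x\in S$, and reject with probability at least $1-\eps$ otherwise.
\end{itemize}

A Bloom filter uses about $1.44\,n\log\eps^{-1}$ bits. The standard improvement, due to Carter et al.\ \cite{CFG78}, hashes each key to a \emph{fingerprint} in a range of size $n/\eps$ and stores the set of fingerprints. This takes at most
\begin{equation}
n\log\eps^{-1}+n\log e+O(1) \label{eq:fp}
\end{equation}
bits. Over a large universe the first term is necessary \cite{CFG78}, and for a set that is given in advance it is essentially sufficient \cite{DP08,Por09}. We call the space used beyond $n\log\eps^{-1}$ the \emph{redundancy}.

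Lovett and Porat \cite{LP13} proved that, for each constant $\eps$, an incremental filter has redundancy at least $f(\eps)n$ for some $f(\eps)>0$. Kuszmaul and Walzer \cite{KW24} showed that redundancy $o(n)$ is achievable when $\eps=o(1)$. In contrast, filters that also support deletions need all of \eqref{eq:fp}, up to $o(n)$ bits, in that regime \cite{KLZ25}. Thus the optimal redundancy at small error rates is understood for static sets and for fully dynamic sets. For insertions alone, its order of growth was not known.

\paragraph{The cost of insertions.}
We prove that, for $2^{-n^{1/3}}\le\eps\le1/2$ and $U=\omega(n\eps^{-1}\log\eps^{-1})$, the optimal space is
\[
n\log\eps^{-1}+\Theta\left(\frac{n}{\log\eps^{-1}}\right)
\]
bits (Theorems~\ref{thm:warm} and~\ref{thm:upper}).\footnote{The universe cannot be arbitrary. If $n\le U\le n/(e\eps)$, then $S$ can be stored exactly in $\lceil n\log\eps^{-1}\rceil$ bits.} For $\eps=o(1)$, the two bounds on the redundancy are within a factor of two of each other. The leading constant is at least $\frac{\pi^2}{6}\log^2e>3.42$ (Theorem~\ref{thm:small}) and at most $6.79$.

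\paragraph{High-level approach.}
Our lower bound resembles that of Hu, Kuszmaul, Liang, and Zhou \cite{HKLZ26} for value-dynamic retrieval. They classify the non-keys by testing a memory configuration against operations that never took place, and obtain a dichotomy. If some non-keys are unconstrained by the real keys, then the structure is solving a harder problem than it was asked to, and pays for that. If not, then a decoder who learns the real keys one by one can use each of them to eliminate candidates for the rest.

For filters, we call a key \emph{locked} if it could have been inserted on the way to the current configuration, and \emph{free} otherwise. Consider the moment when about $n/\log\eps^{-1}$ insertions remain. If few keys are locked, then the configuration is a filter with an error rate well below $\eps$, which is expensive. If many are locked, then the early keys explain a constant fraction of the final accepted set. A decoder can nearly rule out that part when looking for the late keys, and so gains $\Omega(1)$ bits on each of them. The explicit constants come from applying this tradeoff at all times at once.

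The same tradeoff also tells us what an optimal filter must do. It has to give up its free keys gradually, at the rate at which the memory set aside for future insertions is used up. Our construction stores long fingerprints at first, and then repeatedly \emph{folds} their range in half by a two-to-one map. The map is chosen so that many more of the stored fingerprints collide than would by chance. Such a map is costly to describe. The main step is to show that, for the right number of collisions, this cost is an advance payment on space that the final filter needs anyway.

\paragraph{Constant error rates.}
For every constant $\eps$ and every $U=\omega(n)$, we prove a lower bound given by an explicit series (Theorem~\ref{thm:const}). The natural test case is $\eps=1/2$, where the Bloom filter uses $n\log e\approx1.443n$ bits. The best previous lower bound that we know of for this case is about $1.13n$ bits \cite{LP13}. We raise it to $1.35n$ bits. We also show that one fold gives a filter with $1.425n$ bits (Proposition~\ref{prop:half}).

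We do not determine the exact leading constant in either regime. Our constructions are information-theoretic, and we leave open whether they can be made fast.

\paragraph{Paper outline.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:warm} proves the inequality behind all of our lower bounds and, as a warm-up, deduces the bound of $\Omega(n/\log\eps^{-1})$. Sections~\ref{sec:small} and~\ref{sec:const} obtain explicit constants for vanishing and for constant error rates. Section~\ref{sec:upper} gives the matching upper bound and can be read independently. The appendices contain the construction for $\eps=1/2$ and the numerical evaluations.

\subsection{Related Work}

\paragraph{Incremental filters.}
The closest earlier lower bound is that of Lovett and Porat \cite{LP13}. They associate with a memory state the keys that occur on paths to it, and compare this set at an intermediate time and at the end. Our locked keys are a variant of these sets, and our warm-up is close to their argument. Their model allows a key to be inserted repeatedly, which we do not need. The closest earlier upper bound is that of Kuszmaul and Walzer \cite{KW24}. To our knowledge, the idea of converting long fingerprints into a static filter shortly before the end, and keeping the last keys on the side, is theirs. A single conversion of this kind gives redundancy $O(n(\log\log\eps^{-1})^2/\log\eps^{-1})$, and we use one as our last step. Filters whose capacity is unknown in advance obey different bounds \cite{PSW13}.

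\paragraph{Filters with deletions.}
Kuszmaul, Liang, and Zhou \cite{KLZ25} send keys one at a time, each as an element of the difference of two accepted sets. Our protocol uses the same device, with weights that keep it efficient at constant $\eps$. Chen, Shen, and Yu \cite{CSY26} prove that the redundancy is $\Omega(n)$ for every constant $\eps$ and $U=\omega(n)$, by an argument that uses deletions. Theorem~\ref{thm:const} applies in their model as well. Constant-time succinct fingerprint filters are given in \cite{BFK22,BHK26}.

\paragraph{Shrinking and tuning hash ranges.}
For incremental retrieval, Kuszmaul et al.\ \cite{KPX25} spend memory reserved for future keys on longer fingerprints. They then shorten the fingerprints in rounds, by maps chosen to \emph{avoid} collisions. We borrow this outline. Halving a Bloom filter by a fixed map is a standard trick \cite{BM04}, and choosing among hash functions so as to set fewer bits was studied in \cite{LM07,HKL07}. The new ingredient in our construction is Lemma~\ref{lem:fold}, which identifies a number of collisions at which halving wastes almost nothing.

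\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$, and use $\log$ and $\ln$ for the binary and natural logarithms. Throughout,
\[
L=\ln\eps^{-1}\qquad\text{and}\qquad h(z)=-z\ln z-(1-z)\ln(1-z).
\]
Unless stated otherwise, asymptotics are for $n\to\infty$, and $\eps$ and $U$ may depend on $n$.

\paragraph{Computational model.}
As in \cite{KLZ25,CSY26}, a filter has free access to a read-only random tape. Each operation is a function of its argument, the tape, and the \defn{memory configuration}. We charge only for the memory kept between operations. After any fixed sequence of at most $n$ distinct insertions, every inserted key must be accepted on every tape, and every other fixed key must be accepted with probability at most $\eps$. The lower bounds hold even if the operations are told the current number of keys. The upper bounds hold even if keys may be inserted repeatedly.

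Theorems are stated in bits, but the proofs are shorter in nats. A filter uses \defn{$M$ nats} if it has at most $e^M$ configurations, in which case it fits in $\lceil M\log e\rceil$ bits. Note that $nL+cn/L$ nats are $n\log\eps^{-1}+(c\log^2e)\,n/\log\eps^{-1}$ bits.

\paragraph{Encoding arguments.}
We phrase the lower bounds as one-way communication games, and measure each message by its conditional entropy in nats. We use Gibbs' inequality in the following form (see \cite{CT06}).

\begin{fact}\label{fact:gibbs}
Let $X$ take finitely many values. Suppose that $Y$ determines nonnegative weights $w(\cdot)$ on these values, with total weight $Z$, and that $w(X)>0$ always. Then $H(X\mid Y)\le\E[\ln(Z/w(X))]$.
\end{fact}

\section{Warm-Up: Lower Bound up to Constant Factors}
\label{sec:warm}

This section establishes the order of growth in the lower bound.

\begin{theorem}\label{thm:warm}
Let $\eps\le1/2$, $\log\eps^{-1}=o(n)$, and $U=\omega(n\eps^{-1}\log\eps^{-1})$. Every incremental filter uses at least $n\log\eps^{-1}+\Omega(n/\log\eps^{-1})$ bits.
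\end{theorem}

\subsection{Intuition}

Suppose for now that the accepted set only grows, and that it covers an $a_t$ fraction of the universe after $t$ insertions. The configuration at time $t$ is a filter for $t$ keys with error rate $a_t$, so $M\ge t\ln(1/a_t)$. If $M\approx nL$ and $t=n-n/L$, this forces $a_t=\Omega(\eps)$.

Now let Alice send the final configuration to Bob, followed by the keys in order. Once Bob has the first $t$ keys, he can rebuild the configuration at time $t$. A later key is unlikely to have been accepted at that time, but it is certainly accepted at the end. It therefore usually lies in a known set of density $\eps-a_t$. This saves $L+\Omega(1)$ nats on each of the last $n/L$ keys.

The supposition needs repair, because a filter may accept a key now and reject it later. It may even use the promise that insertions are distinct to learn that certain histories did not occur. We handle this by drawing each key from its own pool, and considering only alternative histories that stay out of the pools of future keys.

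\subsection{Notation and Tools}

In this subsection, $\eps\in(0,1)$ and $U\ge2n$ are arbitrary. Fix a filter that uses $M$ nats, and let $K=\lfloor U/n\rfloor$ and $\delta=1/K$.

\paragraph{The communication game.}
The public randomness $R$ consists of the filter's tape and an independent, uniformly random sequence $P_1,\dots,P_n$ of disjoint $K$-element subsets of $[U]$, called \defn{pools}. Write $P_{\le t}=P_1\cup\dots\cup P_t$. Alice draws each $x_i$ uniformly and independently from $P_i$. Let $D_t$ be the configuration after inserting $x_1,\dots,x_t$.

\begin{definition}
A \defn{witness} for a key $y$ at time $t$ is a sequence of $t$ distinct keys from $P_{\le t}\cup\{y\}$ that contains $y$ and whose insertion, on the same tape, produces $D_t$. The key $y$ is \defn{locked} at time $t$ if it has a witness, and \defn{free} otherwise.
\end{definition}

Anyone who knows $R$ and $D_t$ can tell which keys are locked at time $t$. At time $0$, all keys are free.

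\begin{observation}\label{obs:lock}
The keys $x_1,\dots,x_t$ are locked at time $t$. Every key that is locked at time $t$ is accepted by $D_t$, and is locked at all later times.
\end{observation}
\begin{proof}
The true history is a witness for each of $x_1,\dots,x_t$. A witness is a legal history, so a locked key must be accepted. Finally, let $y$ have a witness at time $t<n$. If $y=x_{t+1}$, then $y$ is locked at time $t+1$ by the first statement. Otherwise $x_{t+1}\notin P_{\le t}\cup\{y\}$, and appending $x_{t+1}$ gives a witness at time $t+1$.
\end{proof}

\paragraph{The fraction of free keys.}
For $1\le i\le t$, let $y$ be uniform in $P_i\setminus\{x_i\}$, and let $r_t$ be the probability that $y$ is free at time $t$. This probability does not depend on $i$. Indeed, for every $i$, the sequence $(x_1,\dots,x_t,y)$ is a uniform sequence of distinct keys, $P_{\le t}$ is a uniform set of size $tK$ containing them, and the tape is independent of both. Set $r_0=1$. For $0\le t<n$, let $\rho_t$ be the probability that a uniform key of $P_{t+1}$ is free at time $t$.

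\begin{lemma}\label{lem:mono}
We have $r_{t+1}\le\rho_t\le r_t$ for $0\le t<n$, and $r_n\ge1-\eps$.
\end{lemma}
\begin{proof}
Let $y$ be uniform in $P_{t+1}\setminus\{x_{t+1}\}$. Given $R$ and $x_1,\dots,x_t$, it is uniform in $P_{t+1}$. If it is free at time $t+1$, then it was free at time $t$. Hence $r_{t+1}\le\rho_t$.

For $t\ge1$, compare the experiments that define $r_t$ and $\rho_t$. In both, $(x_1,\dots,x_t,y)$ is a uniform sequence of distinct keys, and the set from which a witness may be drawn is a uniform superset of these keys. This set has size $tK$ for $r_t$, and size $tK+1$ for $\rho_t$. Couple the experiments so that the second set contains the first. A witness in the first is then a witness in the second, so $\rho_t\le r_t$. For $t=0$, both equal $1$.

In the experiment for $r_n$, the key $y$ is not inserted, and the tape is independent of $(x_1,\dots,x_n,y)$. So $y$ is accepted with probability at most $\eps$, and by Observation~\ref{obs:lock} it is locked with probability at most $\eps$.
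\end{proof}

\paragraph{A general inequality.}
For $0\le b<r$, define
\begin{equation}
\phi(r,b)=r\ln\frac{r}{r-b}=\sum_{j\ge1}\frac{b^j}{j\,r^{j-1}}. \label{eq:phi}
\end{equation}
The series shows that $\phi$ is nonincreasing in $r$ and increasing in $b$.

\begin{proposition}\label{prop:general}
For every $t\in[n]$, we have $\displaystyle M\ge\sum_{i=0}^{t-1}\phi\big(r_i,(1-\delta)r_t\big)$.
\end{proposition}
\begin{proof}
Alice sends $D_t$, and then $x_1,\dots,x_t$ in order. By the chain rule,
\begin{equation}
t\ln K=H(x_1,\dots,x_t\mid R)\le M+\sum_{i=1}^tH(x_i\mid R,D_t,x_1,\dots,x_{i-1}). \label{eq:chain}
\end{equation}
Fix $i$, and let $\rho=\rho_{i-1}$ and $b=(1-\delta)r_t$. Lemma~\ref{lem:mono} gives $\rho\ge r_t>b$. When $x_i$ is about to be sent, Bob knows both $D_{i-1}$ and $D_t$. He gives each $y\in P_i$ the weight
\[
w(y)=\begin{cases}
1&\text{if $y$ is locked at time $i-1$,}\\
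\rho/(\rho-b)&\text{if $y$ is free at time $i-1$ and locked at time $t$,}\\
0&\text{if $y$ is free at time $t$.}
\end{cases}
\]
By Observation~\ref{obs:lock}, these cases partition $P_i$, and $w(x_i)>0$.

The expected fraction of $P_i$ in the first case is $1-\rho$. The expected fraction in the third case is $b$, since $x_i$ is locked at time $t$ and a random one of the other $K-1$ keys is free with probability $r_t$. So the total weight $Z$ satisfies
\[
\E[Z]=K\Big(1-\rho+(\rho-b)\cdot\frac{\rho}{\rho-b}\Big)=K.
\]
The key $x_i$ is free at time $i-1$ with probability $\rho$, so $\E[\ln w(x_i)]=\phi(\rho,b)\ge\phi(r_{i-1},b)$. By Fact~\ref{fact:gibbs} and Jensen's inequality, the $i$-th term of the sum in \eqref{eq:chain} is at most $\ln K-\phi(r_{i-1},b)$. Summing over $i$ completes the proof.
\end{proof}

Let $a_t=1-r_t$, so that $0=a_0\le a_1\le\dots\le a_n\le\eps$, and let $\eps'=\eps+\delta$. We record two consequences of Proposition~\ref{prop:general}. Since $\phi(r_i,b)\ge\phi(1,b)=\ln\frac1{1-b}$,
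\begin{equation}
M\ge t\ln\frac{1}{a_t+\delta}\qquad\text{for every }t\in[n]. \label{eq:A}
\end{equation}
Since $(1-\delta)r_n\ge1-\eps'$, we also have, provided $\eps'\le1$,
\begin{equation}
M\ge\sum_{i=0}^{n-1}\phi(1-a_i,\,1-\eps'). \label{eq:B}
\end{equation}

\subsection{The Lower Bound}

We now prove Theorem~\ref{thm:warm}. Its assumptions give $\delta=o(\eps/L)$. Let $m=\lfloor n/(4L)\rfloor$. Then $m=\Theta(n/L)$, and $m\le0.37n$ because $L\ge\ln2$. Take $n$ to be sufficiently large.

\paragraph{Case 1: Few keys are locked.}
Suppose that $a_{n-m}\le\eps/10$. Then $a_{n-m}+\delta\le\eps/e^2$, and \eqref{eq:A} gives
\[
M\ge(n-m)(L+2)\ge nL-n/4+1.26n\ge nL+n.
\]

\paragraph{Case 2: Many keys are locked.}
Otherwise, $a_i>\eps/10$ for all $i\ge n-m$. By \eqref{eq:phi} and the inequality $(1-a)^{1-j}\ge1+(j-1)a$,
\[
\phi(1-a,b)-\phi(1,b)\ge a\sum_{j\ge2}\frac{j-1}{j}\,b^j\ge\frac{ab^2}{2(1-b)}.
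\]
For $a>\eps/10$ and $b=1-\eps'$, the right side is at least $1/80-o(1)$. So \eqref{eq:B} gives
\[
M\ge n\ln\frac1{\eps'}+\frac{m}{100}\ge nL-\frac{n\delta}{\eps}+\frac m{100}=nL+\Omega(n/L).
\]
In both cases $M\ge nL+\Omega(n/L)$, which proves Theorem~\ref{thm:warm}.

\section{Lower Bound for Vanishing Error Rates}
\label{sec:small}

We next obtain an explicit constant when $\eps=o(1)$.

\begin{theorem}\label{thm:small}
Let $\eps=o(1)$, $\log\eps^{-1}=o(n)$, and $U=\omega(n\eps^{-1}\log\eps^{-1})$. Every incremental filter uses at least
\[
n\log\eps^{-1}+\Big(\frac{\pi^2}{6}\log^2e-o(1)\Big)\frac{n}{\log\eps^{-1}}
\]
bits.
\end{theorem}

\paragraph{Intuition.}
When $sn/L$ insertions remain, the filter has about $s$ spare nats per key. So at least an $e^{-s}$ fraction of its final accepted set is already locked. The next key then costs an extra $-\ln(1-e^{-s})$ nats, and this function of $s$ integrates to $\pi^2/6$.

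\begin{proof}
As before, $\delta=o(\eps/L)$. We may assume that $M\le nL+2n/L$. Fix constants $T>0$ and $\eta\in(0,1)$. Uniformly over $1\le m\le Tn/L$, we have $M/(n-m)\le L+mL/n+o(1)$. Thus \eqref{eq:A} gives, for large $n$,
\begin{equation}
a_{n-m}\ge e^{-M/(n-m)}-\delta\ge(1-\eta)\,\eps'e^{-mL/n}. \label{eq:profile}
\end{equation}
Since $a_i\le\eps$ and $\eps L=o(1/L)$, each term of \eqref{eq:B} satisfies
\begin{align*}
\phi(1-a_i,1-\eps')&=(1-a_i)\Big(\ln(1-a_i)+\ln\frac1{\eps'}+\ln\frac1{1-a_i/\eps'}\Big)\\
&\ge L-o(1/L)+(1-\eps)\ln\frac1{1-a_i/\eps'}.
\end{align*}
The last logarithm is nonnegative. We bound it by \eqref{eq:profile} when $n-i\le Tn/L$, and by zero otherwise. This produces a Riemann sum with step $L/n=o(1)$, so
\[
M\ge nL+\frac nL\left(\int_0^T\ln\frac1{1-(1-\eta)e^{-s}}\,ds-o(1)\right).
\]
As $T\to\infty$ and $\eta\to0$, the integral increases to $\sum_{j\ge1}\int_0^\infty\frac{e^{-js}}{j}\,ds=\pi^2/6$.
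\end{proof}

\section{Lower Bound for Constant Error Rates}
\label{sec:const}

For constant $\eps$, inequality \eqref{eq:A} loses too much, and we use Proposition~\ref{prop:general} in full at every time. To state the result, let
\[
G(\theta)=\sum_{i\ge1}\frac1{i(i-\theta)}.
\]
For each integer $j\ge1$, this function increases from $-\infty$ to $\infty$ on $(j,j+1)$. Let $\theta_j$ be its root in that interval, and let $c_j=1/\big(\theta_j(\theta_j-1)G'(\theta_j)\big)>0$.

\begin{theorem}\label{thm:const}
Let $\eps\in(0,1)$ be a constant and let $U=\omega(n)$. Every incremental filter uses at least
\[
\frac{(1-\eps)\log e}{6/\pi^2-\sum_{j\ge1}c_j(1-\eps)^{\theta_j}}\cdot n-o(n)
\]
bits. For $\eps=1/2$ and large $n$, this is more than $1.35n$ bits.
\end{theorem}

\paragraph{Intuition.}
Proposition~\ref{prop:general} gives one inequality for each time, and each key contributes to all the inequalities after its insertion. We look for a nonnegative combination of them in which every key contributes the same amount, whatever the values $r_i$ may be. In the variables $u_i=-\ln r_i$, this is a convolution equation. We truncate the series \eqref{eq:phi} so that the equation can be solved by partial fractions.

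\paragraph{Choosing the weights.}
For an integer $J\ge2$, let
\[
g_J(x)=\sum_{i=1}^J\frac{e^{-ix}}{i}\qquad\text{and}\qquad G_J(\theta)=\sum_{i=1}^J\frac1{i(i-\theta)}.
\]
For $1\le j<J$, define $\theta_{j,J}$ and $c_{j,J}$ from $G_J$ as $\theta_j$ and $c_j$ were defined from $G$.

\begin{lemma}\label{lem:weights}
There is a nonnegative measure $\mu_J$ on $[0,\infty)$ such that, for all $x\ge0$,
\[
\int_{[0,x]}g_J(x-s)\,d\mu_J(s)=e^{-x}
\qquad\text{and}\qquad
\mu_J([0,x])=\frac1{G_J(0)}-\sum_{j<J}c_{j,J}\,e^{-\theta_{j,J}x}.
\]
\end{lemma}
\begin{proof}
The Laplace transform of $g_J$ is $G_J(-p)$. Consider the rational function $F(p)=1/\big((p+1)G_J(-p)\big)$. The numerator of $G_J$ has degree $J-1$, so the $\theta_{j,J}$ are all of its zeros, and they are simple. There is no pole of $F$ at $p=-1$, because $G_J$ has a pole at $1$. The residue of $F$ at $-\theta_{j,J}$ is $1/\big((\theta_{j,J}-1)G_J'(\theta_{j,J})\big)=\theta_{j,J}c_{j,J}$, and $F(p)\to1/g_J(0)$ as $p\to\infty$. Hence
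\[
F(p)=\frac1{g_J(0)}+\sum_{j<J}\frac{\theta_{j,J}\,c_{j,J}}{p+\theta_{j,J}}.
\]
This is the Laplace transform of the measure $\mu_J$ with an atom of mass $1/g_J(0)$ at $0$ and with density $\sum_{j<J}\theta_{j,J}c_{j,J}e^{-\theta_{j,J}s}$ for $s>0$. The convolution of $g_J$ and $\mu_J$ is continuous on $[0,\infty)$ and has transform $1/(p+1)$, so it equals $e^{-x}$. The total mass of $\mu_J$ is $F(0)=1/G_J(0)$. Subtracting the mass of $(x,\infty)$ gives the second identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Fix $J$. Let $u_i=-\ln r_i$ and $V=-\ln(1-\eps)$, so that $0=u_0\le\dots\le u_n\le V$. Keeping the first $J$ terms of \eqref{eq:phi} in Proposition~\ref{prop:general} gives, for $0\le t\le n$,
\[
\sum_{i<t}e^{-u_i}g_J(u_t-u_i)\le(1-\delta)^{-J}M.
\]
Given $v\ge0$, apply this to the largest $t<n$ with $u_t\le v$. Since $g_J$ is decreasing, and the term for $i=t$ is at most $g_J(0)$, we obtain
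\[
\sum_{i<n:\ u_i\le v}e^{-u_i}g_J(v-u_i)\le(1-\delta)^{-J}M+g_J(0).
\]
Substitute $v=V-s$ and integrate over $s\in[0,V]$ against $\mu_J$. By Lemma~\ref{lem:weights}, each $i\in\{0,\dots,n-1\}$ contributes exactly $e^{-u_i}e^{-(V-u_i)}=1-\eps$. Thus
\[
(1-\eps)n\le\big((1-\delta)^{-J}M+g_J(0)\big)\,\mu_J([0,V]).
\]
Since $\delta=o(1)$, it follows that $\liminf_{n}M/n\ge(1-\eps)/\mu_J([0,V])$ for every $J$.

As $J\to\infty$, the functions $G_J$ and $G_J'$ converge to $G$ and $G'$, locally uniformly away from the positive integers. So $\theta_{j,J}\to\theta_j$ and $c_{j,J}\to c_j$ for each $j$, and $G_J(0)\to\pi^2/6$. By Fatou's lemma,
\[
\limsup_{J\to\infty}\mu_J([0,V])\le\frac6{\pi^2}-\sum_{j\ge1}c_j(1-\eps)^{\theta_j}.
\]
The right side is positive: filters with $M=O(n)$ exist, so the previous paragraph bounds $\mu_J([0,V])$ away from zero. This proves the general bound. Appendix~\ref{app:num} evaluates it at $\eps=1/2$.
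\end{proof}

\section{Upper Bound for Incremental Filters}
\label{sec:upper}

In this section we match Theorem~\ref{thm:warm}. Let $\kappa=\sum_{j\in\mathbb Z}h(e^{-2^j})$. Appendix~\ref{app:num} shows that $\kappa<3.26$, and hence $\kappa\log^2e<6.79$.

\begin{theorem}\label{thm:upper}
Let $2^{-n^{1/3}}\le\eps\le1/2$. For every $U$, there is an incremental filter that always uses at most $n\log\eps^{-1}+O(n/\log\eps^{-1})$ bits. If $\eps=o(1)$, then it uses at most
\[
n\log\eps^{-1}+\big(\kappa\log^2e+o(1)\big)\frac n{\log\eps^{-1}}
\]
bits.
\end{theorem}

\paragraph{Intuition.}
Suppose that keys are hashed to $q$ cells, of which $k$ are occupied. The filter can afford to accept $Q\approx\eps q$ cells. Split the cost of storing the occupied cells as
\begin{equation}
\ln\binom qk=\Pi(q,Q,k)+\ln\binom Qk,\qquad\text{where}\quad\Pi(q,Q,k)=\ln\binom qk-\ln\binom Qk. \label{eq:split}
\end{equation}
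We call $\Pi$ the \defn{price}. It is the cost of naming some $Q$ cells that include the occupied ones, which is all that a static filter needs. The second term says which of those $Q$ cells are still empty. It keeps insertions cheap: if a fraction $z$ of them are empty, then one more key raises the price by about $L+\ln(1/z)$. While $m$ insertions remain, we can spend $mL$ nats on the second term, but eventually it has to go.

Discarding it all at once would force the remaining keys into a separate filter, at an extra cost of roughly $\ln L$ each. This resembles the logarithmic cost per dynamic key in partially value-dynamic retrieval \cite{HKLZ26}. We avoid that cost by discarding the term in steps. Each step halves $q$ and $Q$, and replaces $z$ by $z^2$, as a random pairing of the $Q$ cells would. We will see that describing such a step costs essentially the amount by which it lowers the price.

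\paragraph{Fixing the randomness.}
We use the following standard covering argument, as in \cite[Appendix A]{HKLZ26}.

\begin{lemma}\label{lem:list}
Suppose that a random object is good for each of $N$ instances with probability at least $\gamma>0$. Then some list of at most $(\ln N+1)/\gamma$ objects contains a good object for every instance.
\end{lemma}
\begin{proof}
Take $\ell=\lfloor(\ln N)/\gamma\rfloor+1$ independent objects. The expected number of instances with no good object is at most $Ne^{-\gamma\ell}<1$.
\end{proof}

Our lists depend only on $n$ and $\eps$. They are part of the algorithm, and the filter stores indices into them.

\paragraph{Building blocks.}
In the next two lemmas, $k\le Q\le q$ and $\Lambda=\ln(k+1)+\ln\big(\ln\binom qk+1\big)$.

\begin{lemma}[Sealing]\label{lem:seal}
Given a set $O\subseteq[q]$ of size $k$, one can specify a set $A$ of size $Q$ with $O\subseteq A\subseteq[q]$ using at most $\Pi(q,Q,k)+\Lambda$ nats.
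\end{lemma}
\begin{proof}
A uniform set of size $Q$ contains $O$ with probability $\binom Qk/\binom qk$. Apply Lemma~\ref{lem:list}.
\end{proof}

A \defn{fold} of $[q]$ is a map $\pi:[q]\to[q/2]$ under which every cell has exactly two preimages.

\begin{lemma}[Folding]\label{lem:fold}
Let $Q$ and $q$ be even, and let $p=p(Q,k)=\big\lfloor\frac{(k+1)(k+2)}{2(Q+3)}\big\rfloor$. Then $|p-k^2/(2Q)|\le1$. Given a set $O\subseteq[q]$ of size $k$, one can specify a fold $\pi$ with $|\pi(O)|=k-p$ using at most
\[
\Pi(q,Q,k)-\Pi(q/2,\,Q/2,\,k-p)+\Lambda
\]
nats.
\end{lemma}
\begin{proof}
The first statement follows from
\[
\frac{(k+1)(k+2)}{2(Q+3)}-\frac{k^2}{2Q}=\frac{3k(Q-k)+2Q}{2Q(Q+3)}\in[0,1].
\]
Fix a fold of $[Q]$. The number of $k$-element sets whose image has size $k-i$ is
\[
N(Q,i)=\binom{Q/2}{k-i}\binom{k-i}{i}2^{k-2i},
\]
since we choose the image, the $i$ cells of it that are hit twice, and one preimage of each remaining cell. The feasible range is $\max(0,k-Q/2)\le i\le\lfloor k/2\rfloor$. It contains $p$, because
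\[
k-\frac Q2\le\frac{k^2}{2Q}\le\frac{(k+1)(k+2)}{2(Q+3)}<\frac{k+1}2.
\]
Within this range,
\[
\frac{N(Q,i+1)}{N(Q,i)}=\frac{(k-2i)(k-2i-1)}{4(i+1)(Q/2-k+i+1)}.
\]
The numerator minus the denominator equals $(k+1)(k+2)-2(i+1)(Q+3)$. So the ratio is at least $1$ exactly when $i+1\le p$, and $N(Q,\cdot)$ is maximized at $p$. Its at most $k+1$ nonzero values sum to $\binom Qk$, so $N(Q,p)\ge\binom Qk/(k+1)$.

By symmetry, a uniformly random fold of $[q]$ maps $O$ to exactly $k-p$ cells with probability $N(q,p)/\binom qk$. The expressions for $N(q,p)$ and $N(Q,p)$ differ only in their first factor. Therefore
\[
\frac{N(q,p)}{\binom qk}
=\frac{N(Q,p)}{\binom Qk}\cdot\frac{\binom Qk}{\binom qk}\cdot\frac{\binom{q/2}{k-p}}{\binom{Q/2}{k-p}}
\ge\frac{e^{-\Pi(q,Q,k)+\Pi(q/2,Q/2,k-p)}}{k+1}.
\]
Apply Lemma~\ref{lem:list} to the $\binom qk$ possible sets $O$.
\end{proof}

\paragraph{Choosing the parameters.}
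If $L$ is at most any fixed constant, then the fingerprint bound \eqref{eq:fp} already proves Theorem~\ref{thm:upper}. So assume that $L$ is sufficiently large. For the rest of the section, asymptotics are for $L\to\infty$, uniformly over $n\ge L^3$.

The filter runs through phases $j=j_0,\dots,j_1$, where the integers $j_0<0<j_1$ are given by
\[
L^{-2}/2<2^{j_0}\le L^{-2}\qquad\text{and}\qquad 2\ln\ln L\le2^{j_1}<4\ln\ln L.
\]
There are $O(\ln L)$ phases. Round $n$ up to a multiple of $2^{j_1}$, which changes the claimed bound by $O(L\ln\ln L)=o(n/L)$. Define
\[
\tau(x)=\frac{h(e^{-x})}x=e^{-x}+\frac{1-e^{-x}}{x}\ln\frac1{1-e^{-x}}.
\]
The second expression shows that $\tau$ is decreasing. From $h(z)=h(1-z)\le z\ln(e/z)$, we get
\begin{equation}
\tau(x)\le\ln(e/x)\ \text{ for }x\le1,\qquad\tau(x)\le2e^{-x}\ \text{ for }x\ge1. \label{eq:tau}
\end{equation}
The number of insertions left at the end of phase $j$ will be
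\[
m_j=\big\lceil(1+L^{-1/2})\,\tau(2^j)\,n/L\big\rceil.
\]
Set $m_{j_0-1}=n$, and write $m_*=m_{j_1}$. By \eqref{eq:tau},
\begin{equation}
m_{j_0}=O\Big(\frac{n\ln L}L\Big)\qquad\text{and}\qquad m_*=O\Big(\frac n{L\ln^2L}\Big). \label{eq:m}
\end{equation}
Phase $j$ has length $d_j=m_{j-1}-m_j\ge0$. Its table sizes are
\[
Q_j=n/2^j\qquad\text{and}\qquad q_j=2^{j_1-j}\big\lceil(Q_{j_1}+m_*)/\eps\big\rceil.
\]
Both are even for $j<j_1$, and both halve from one phase to the next. So $L'=\ln(q_j/Q_j)$ does not depend on $j$, and
\begin{equation}
L\le L'\le L+(m_*+1)/Q_{j_1}=L+o(1/L). \label{eq:Lprime}
\end{equation}

\paragraph{The data structure.}
The tape supplies a uniformly random function $f:[U]\to[q_{j_0}]$. In phase $j$, the memory holds the indices of folds $\pi_{j_0},\dots,\pi_{j-1}$, a set $O\subseteq[q_j]$ of occupied cells, and a counter. The \defn{cell} of a key $x$ is $\pi_{j-1}(\cdots\pi_{j_0}(f(x))\cdots)$. Initially, $O$ is empty and the counter is zero.

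\paragraph{Operations.}
A query accepts $x$ if its cell is in $O$. Inserting a key that is already accepted does nothing. Any other insertion is \defn{effective}: it adds the key's cell to $O$ and increments the counter. Phase $j$ ends as soon as it has had $d_j$ effective insertions. The filter then does one of two things.
\begin{itemize}
\item If $j<j_1$, it chooses $\pi_j$ by Lemma~\ref{lem:fold} with parameters $(q_j,Q_j,|O|)$, and replaces $O$ by $\pi_j(O)$.
\item If $j=j_1$, it chooses a set $A\supseteq O$ of size $Q_{j_1}$ by Lemma~\ref{lem:seal}, stores the index of $A$, and empties $O$. From then on, a query accepts if the cell is in $A\cup O$. Effective insertions continue to add cells to $O$.
\end{itemize}
The size $k_j$ of $O$ at the end of phase $j$, just before folding or sealing, does not depend on the input:
\[
k_{j_0}=d_{j_0}\qquad\text{and}\qquad k_{j+1}=k_j-p(Q_j,k_j)+d_{j+1}.
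\]
The next claim shows that the two lemmas apply, and that the second term of \eqref{eq:split} fits in the memory reserved for future keys. Let $z_j=1-k_j/Q_j$ and $\lambda_j=-\ln z_j$.

\begin{claim}\label{clm:load}
For every phase $j$, we have $k_j<Q_j$, $\ |\lambda_j/2^j-1|\le L^{-3/4}$, and $\ln\binom{Q_j}{k_j}\le m_jL$.
\end{claim}
\begin{proof}
We prove the first two statements by induction. By \eqref{eq:m}, $k_{j_0}/Q_{j_0}=2^{j_0}(1-O(\ln L/L))$. Since $2^{j_0}\le L^{-2}$, this gives $|\lambda_{j_0}/2^{j_0}-1|=O(\ln L/L)$.

Suppose that the statements hold through some phase $j<j_1$. The recurrence gives $z_{j+1}=z_j^2-\xi_j$, where
\[
\xi_j=\frac{d_{j+1}+k_j^2/(2Q_j)-p(Q_j,k_j)}{Q_{j+1}},
\qquad
|\xi_j|\le\frac{m_{j_0}+1}{Q_{j+1}}=O\Big(\frac{2^{j+1}\ln L}{L}\Big).
\]
By the induction hypothesis, $z_j^2\ge\exp(-2^{j_1}(1+L^{-3/4}))\ge(\ln L)^{-5}$. Hence $|\xi_j|/z_j^2=O(2^{j+1}\ln^6L/L)=o(1)$. It follows that $z_{j+1}>0$ and
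\[
\Big|\frac{\lambda_{j+1}}{2^{j+1}}-\frac{\lambda_j}{2^j}\Big|=\frac{|\ln(1-\xi_j/z_j^2)|}{2^{j+1}}=O\Big(\frac{\ln^6L}L\Big).
\]
The implied constant is absolute. Adding these errors over the $O(\ln L)$ phases so far gives $O(\ln^7L/L)\le L^{-3/4}$, which completes the induction.

For the third statement, note that $h$ is concave and vanishes at $0$ and $1$, so
\[
h(z')\le h(z)\cdot\max\Big\{\frac{z'}z,\frac{1-z'}{1-z}\Big\}\qquad\text{for }z,z'\in(0,1).
\]
Take $z=e^{-2^j}$ and $z'=z_j$. The first ratio is at most $\exp(2^{j_1}L^{-3/4})$. The second is at most $1+L^{-3/4}$, by the concavity of $1-e^{-x}$. Both are at most $1+L^{-1/2}$. Thus
\[
\ln\binom{Q_j}{k_j}\le Q_jh(z_j)\le(1+L^{-1/2})\,n\,\tau(2^j)\le m_jL.\qedhere
\]
\end{proof}

\paragraph{Correctness.}
A key that is accepted stays accepted through insertions, folds, and sealing. So there are no false negatives, and each key causes at most one effective insertion. In particular, at most $m_*$ effective insertions follow the sealing.

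The memory depends on $f$ only through its values at inserted keys. For any other key $y$, the value $f(y)$ is uniform and independent of the memory. Every fold is two-to-one, so the cell of $y$ is also uniform given the memory. The fraction of accepted cells is at most $Q_j/q_j$ in phase $j$, and at most $(Q_{j_1}+m_*)/q_{j_1}$ after sealing. Both are at most $\eps$.

\paragraph{Space.}
The counter determines the phase and $|O|$, and costs $\ln(n+1)$ nats. Since $k_j\le n$ and $\ln q_j=O(L+\ln n)$, each term $\Lambda$ is $O(\ln n)$. These overheads total $O(\ln^2n)=o(n/L)$, and we omit them below.

Write $\Pi_j(k)=\Pi(q_j,Q_j,k)$. For $k<k_j$,
\[
\Pi_j(k+1)-\Pi_j(k)=\ln\frac{q_j-k}{Q_j-k}\le L'+\lambda_j.
\]
Let $F_j$ be the total cost of the folds stored during phase $j$. By Lemma~\ref{lem:fold}, the fold $\pi_i$ costs at most $\Pi_i(k_i)-\Pi_{i+1}(k_{i+1}-d_{i+1})$. Regrouping these terms and using $\Pi_{j_0}(0)=0$ gives
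\begin{equation}
F_j+\Pi_j(k_j)\le\sum_{i=j_0}^j\big(\Pi_i(k_i)-\Pi_i(k_i-d_i)\big)\le(n-m_j)L'+W,
\qquad\text{where } W=\sum_{i=j_0}^{j_1}d_i\lambda_i. \label{eq:tele}
\end{equation}

During phase $j$, we have $|O|\le k_j\le q_j/2$, so storing $O$ costs at most $\ln\binom{q_j}{k_j}$. By \eqref{eq:split} and Claim~\ref{clm:load}, this is at most $\Pi_j(k_j)+m_jL$. So \eqref{eq:tele} bounds the memory by $nL'+W$.

After sealing, the folds and the set $A$ together cost at most $(n-m_*)L'+W$, by Lemma~\ref{lem:seal} and \eqref{eq:tele}. The set $O$ costs at most
\[
m_*\ln\frac{eq_{j_1}}{m_*}\le m_*L'+m_*\ln\frac{en}{m_*}=m_*L'+O\Big(\frac n{L\ln L}\Big),
\]
by \eqref{eq:m}. Using \eqref{eq:Lprime}, the memory is therefore at most $nL+W+o(n/L)$ at all times.

It remains to bound $W$. Claim~\ref{clm:load} gives $\lambda_j\le(1+L^{-3/4})2^j$, and summation by parts gives
\[
\sum_{j=j_0}^{j_1}d_j2^j\le n2^{j_0}+\sum_{j=j_0}^{j_1-1}m_j2^j
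\le\frac n{L^2}+(1+L^{-1/2})\frac nL\sum_{j\in\mathbb Z}h(e^{-2^j})+2^{j_1}.
\]
Hence $W\le(\kappa+o(1))n/L$, and the filter uses at most $nL+(\kappa+o(1))n/L$ nats. This proves Theorem~\ref{thm:upper}.

\appendix

\section{Upper Bound for Error Rate One Half}

At $\eps=1/2$, the Bloom filter is a bit array with one hash function. A single fold is enough to improve on it.

\begin{proposition}\label{prop:half}
For all large $n$ and every $U$, there is an incremental filter with error rate $1/2$ that uses at most $1.425n$ bits.
\end{proposition}

\paragraph{The data structure.}
Let $q$ be the smallest multiple of $100$ that is at least $1.398n$. Hash the keys uniformly to $[2q]$, and store the set $O$ of occupied cells until $|O|=0.22q$. At that point, use Lemma~\ref{lem:list} to choose a fold $\pi:[2q]\to[q]$ with $|\pi(O)|=0.19q$. From then on, store the index of $\pi$ and a $q$-bit array of occupied cells. Queries and insertions work as in Section~\ref{sec:upper}.

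\paragraph{Correctness.}
The accepted set only grows. So there are no false negatives, and it suffices to bound the error after $n$ distinct insertions. The number $T$ of insertions before the fold is a sum of independent geometric variables. It has mean $(2\ln(1/0.89)+o(1))q$ and variance $O(q)$. By Chebyshev's inequality, $0.23306q\le T\le n$ with probability $1-o(1)$.

Just after the fold, $0.81q$ cells are empty. The cells of the later keys, and of any fixed non-key, are independent and uniform in $[q]$. Since $n/q<0.71531$, the non-key is rejected with probability at least
\[
0.81\,e^{-(0.71531-0.23306)}-o(1).
\]
This exceeds $1/2$ for large $n$, because $0.48225<\ln1.62=0.48242\ldots$.

\paragraph{Space.}
Before the fold, the set $O$ takes at most $\log\binom{2q}{0.22q}+O(\log n)\le0.99984q+O(\log n)$ bits. As in the proof of Lemma~\ref{lem:fold}, a random fold is suitable with probability
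\[
\frac{q!\;2^{0.16q}}{(0.03q)!\,(0.16q)!\,(0.81q)!}\bigg/\binom{2q}{0.22q}\ \ge\ 2^{(0.98102-0.99984)q-O(\log n)}.
\]
So its index takes at most $0.0189q$ bits for large $n$. The total is at most $1.0189q+O(\log n)<1.425n$ bits, which proves Proposition~\ref{prop:half}.

\section{Numerical Constants}
\label{app:num}

The $\Theta(n/\log\eps^{-1})$ bound does not depend on the evaluations below. It only needs $\kappa<\infty$, which follows from \eqref{eq:tau}.

\paragraph{The lower bound at one half.}
Let $\psi$ be the digamma function. Then $\theta G(\theta)=\psi(1)-\psi(1-\theta)$. So $\theta_j$ solves $\psi(1-\theta)=\psi(1)$, and $c_j=1/\big((\theta_j-1)\psi'(1-\theta_j)\big)$. The first three values, rounded, are as follows.
\[
\begin{array}{c|ccc}
j&\theta_j&\psi'(1-\theta_j)&c_j\\\hline
1&1.5674&9.44&0.1867\\
2&2.6285&11.21&0.0548\\
3&3.6604&12.56&0.0299
\end{array}
\]
All terms of the series are positive, so
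\[
\sum_{j\ge1}c_j2^{-\theta_j}>0.186\cdot2^{-1.568}+0.054\cdot2^{-2.63}+0.029\cdot2^{-3.67}>0.0737.
\]
Since $6/\pi^2<0.60793$, the coefficient in Theorem~\ref{thm:const} exceeds $(\log e)/(2\cdot0.53423)>1.35$.

\paragraph{The constant in the upper bound.}
For $j=-6,\dots,3$, the terms $h(e^{-2^j})$ are at most
\[
0.0800,\ 0.1374,\ 0.2286,\ 0.3620,\ 0.5285,\ 0.6703,\ 0.6579,\ 0.3965,\ 0.0915,\ 0.0031,
\]
which sum to $3.1558$. By \eqref{eq:tau}, the terms with $j\le-7$ sum to at most $2^{-6}(1+8\ln2)<0.1023$, and the terms with $j\ge4$ sum to less than $10^{-5}$. Hence $\kappa<3.26$.

\end{document}
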